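\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\real}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Lie}{{\mathcal G}}
\newcommand{\Ho}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\he}{\nabla_{\!\Ho}}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title[Uniform subelliptic gradient estimates]{Uniform subelliptic gradient estimates on compact Lie groups and Lie groups of polynomial growth}
\author{Claude}
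\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,\dots,X_m$ be any left-invariant vector fields which generate the Lie algebra of a compact connected Lie group of dimension $n$, and let $1<p<\infty$. We prove that weak solutions of
$$\sum_{i=1}^m X_i^*\left(|\he u|^{p-2}X_iu\right)=0$$
satisfy the interior gradient bound, on balls of every radius, with a constant that depends only on $n$ and $p$. The bound is thus uniform over all left-invariant Riemannian and sub-Riemannian structures.

We also prove it for all connected Lie groups of polynomial growth, and for arbitrary connected Lie groups up to the reciprocal of the volume entropy. In particular, the Cheng--Yau estimate for $p$-harmonic functions holds on homogeneous manifolds with the entropy in place of a curvature bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,\dots,X_m$ be left-invariant vector fields on a connected Lie group $\G$ of dimension $n$, equipped with a left Haar measure. We write
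$$\he u=(X_1u,\dots,X_mu),$$
and for $1<p<\infty$ we denote by $W^{1,p}_{\Ho}(\Omega)$ the space of functions $u\in L^p(\Omega)$ with $|\he u|\in L^p(\Omega)$. We always assume H\"ormander's condition, which here says that the $X_i$ generate the Lie algebra $\Lie$. The local minimizers of $\int|\he u|^p\,dx$ are called $p$-harmonic. They are the weak solutions of
\begin{equation}\label{plap}
\sum_{i=1}^m X_i^*\left(|\he u|^{p-2}X_iu\right)=0 .
\end{equation}
If the $X_i$ form a basis of $\Lie$, this is the $p$-Laplace equation of a left-invariant Riemannian metric.

The regularity theory of \eqref{plap} rests on the gradient bound
\begin{equation}\label{basic}
\sup_{B_{r/2}}|\he u|\le c\left(\frac1{|B_r|}\int_{B_r}|\he u|^p\,dx\right)^{1/p}
\end{equation}
on Carnot--Carath\'eodory balls. In the Heisenberg group it was proved for all $p$ by Zhong \cite{Z17}, and the $C^{1,\alpha}$ theory was completed in \cite{MZ21}. Contact manifolds were treated in \cite{CCLO19}. Domokos and Manfredi \cite{DM18} obtained \eqref{basic} on $\SU(3)$, and on every compact semi-simple group, when the $X_i$ span the orthogonal complement of a Cartan subalgebra. Citti and Mukherjee \cite{CM22} then covered general vector fields of step two. In these works the equation is differentiated, and the constant depends on the commutation relations of the $X_i$. In \cite{CCLO19,DM18} the estimates must also be uniform along a one-parameter family of Riemannian approximations; see \cite{CC16}.

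In Riemannian geometry uniform estimates come from curvature. If the Ricci curvature is at least $-(n-1)k$, a positive $p$-harmonic function in $B_r$ satisfies $|\nabla\log u|\le c(n,p)(r^{-1}+\sqrt k)$ in $B_{r/2}$. This is due to Cheng and Yau \cite{CY75} for $p=2$ and to Wang and Zhang \cite{WZ11} in general. However, the left-invariant metrics of a non-abelian compact group have no common lower Ricci bound. Eldredge, Gordina and Saloff-Coste \cite{EGS18} conjectured that they nevertheless satisfy the doubling condition with a common constant, and proved this for $\SU(2)$. Further cases are in \cite{EGS24,S26}, and nilpotent groups are treated in \cite{BZ26,EGS26}. In the linear case $p=2$, doubling leads to gradient bounds through the heat kernel \cite{SC90,EGS18}. For $p\ne2$ this route is closed, and doubling together with the Poincar\'e inequality gives only H\"older continuity of $u$.

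In this paper we prove that \eqref{basic} holds with $c=c(n,p)$, for all $r$ and for every choice of the $X_i$, first on compact groups and then on all groups of polynomial growth. No assumption is made on the step, the curvature or the size of the commutators. As far as we know, for $p\neq2$ such a uniform bound is new even for the Riemannian metrics of $\SU(2)$. On a general group it holds for radii up to the reciprocal of the volume entropy. It cannot be improved to a uniform modulus of continuity for $\he u$ (Remark \ref{rem:sharp}).

We never differentiate the equation. Instead we compare $u$ with its left translates, as in the Hilbert--Haar theory, and show that the Lipschitz constant of $u$ at scale $r$ exceeds the one at scale $2r$ by at most a factor $1+\eps(r)$, where the $\eps(r)$ have a bounded sum over dyadic scales. Two ingredients are needed. The first is a substitute for the strong comparison principle, obtained by a De Giorgi type iteration on level sets. The second is a uniform and quantitative form of the Zassenhaus--Margulis lemma (compare \cite{BGT12}): with precision $\eps$, the group is approximately nilpotent at all but $O(\log(1/\eps))$ dyadic scales. Its proof borrows the choice of a basis of maximal determinant from \cite{NSW85}, and the use of Brouwer's theorem from Goto's proof of Yamabe's theorem \cite{G69}. We also need the uniform doubling conjectured in \cite{EGS18}, and we derive it from the same construction.

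We give the proofs under one hypothesis on the adjoint representation, which is immediate for compact groups. In the last section we verify it in the general case.

\section{Statements of the Main Results for Compact Groups}

An absolutely continuous curve $\gamma$ is subunitary if $\gamma'=\sum\alpha_iX_i(\gamma)$ with $\sum\alpha_i^2\le1$. The distance $d(x,y)$ is the least time needed to join $x$ to $y$ by such a curve. It is left-invariant and geodesic. We write $|g|=d(e,g)$, $B(x,r)$ for the closed ball, and $B_r=B(e,r)$. Balls are compact, $B(x,r)=xB_r$, and $B_rB_{r'}=B_{r+r'}$.

Consider the equation
\begin{equation}\label{eq}
\sum_{i=1}^m X_i^*\big(a_i(\he u)\big)=0\quad\text{in }\Omega\subset\G ,
\end{equation}
where $a\colon\real^m\to\real^m$ is continuous. We put $\kappa=\max\{2,p\}$ and assume that for some $\delta\ge0$, $0<l\le L$, and all $\xi,\zeta\in\real^m$,
\begin{align}
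\langle a(\xi)-a(\zeta),\xi-\zeta\rangle&\ge l\,(\delta+|\xi|^2+|\zeta|^2)^{\frac{p-\kappa}2}|\xi-\zeta|^\kappa,\label{mono}\\
|a(\xi)|&\le L\,(\delta+|\xi|^2)^{\frac{p-1}2}.\label{growth}
\end{align}
This includes $a(\xi)=(\delta+|\xi|^2)^{\frac{p-2}2}\xi$ and, up to a change of $l$, all the operators of \cite{DM18}. A weak solution is a function $u\in W^{1,p}_{\Ho,\loc}(\Omega)$ with $\int\langle a(\he u),\he\phi\rangle\,dx=0$ for all $\phi\in C_0^\infty(\Omega)$. If $u$ is a solution, so is $x\mapsto u(gx)$.

For $g,h\in\G$ let $[g,h]=ghg^{-1}h^{-1}$. The $0$-fold commutators of a set $E$ are its elements. Its $(k+1)$-fold commutators are the elements $[g,h]$ with $g\in E$ and $h$ a $k$-fold commutator of $E$. We will use the elementary fact that
\begin{equation}\label{expand}
\begin{gathered}
[x_1\cdots x_N,\,y_1\cdots y_{N'}]\ \text{ is a product of the $NN'$ elements }\\
f_{ij}[x_i,y_j]f_{ij}^{-1},\qquad f_{ij}=x_1\cdots x_{i-1}y_1\cdots y_{j-1}.
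\end{gathered}
\end{equation}

If $\G$ is compact, we fix an $\Ad$-invariant norm on $\Lie$. Using the operator norm, let
$$\nu(g)=\max\{\|\Ad g-I\|,\|\Ad g^{-1}-I\|\}.$$
For $t>0$ and an integer $\Lambda\ge2$ define
$$S=S(t,\Lambda)=\{\sigma\in B_{3t}:\nu(\sigma)\le\Lambda^{-4}\}.$$
This set is symmetric and contains $e$. We call the scale $t$ \emph{$\Lambda$-good} if $B_{2t}\subset SB_t$. In that case induction gives
\begin{equation}\label{dense}
B_{Nt}\subset S^NB_t\qquad\text{for all integers }N\ge1 .
\end{equation}

Our main result is the first of the following two theorems. The second is its geometric ingredient.

\begin{theorem}\label{thm:main}
Let $\G$ be a compact connected Lie group of dimension $n$, let $1<p<\infty$, and let $u$ be a weak solution of \eqref{eq}. Then for every ball $B_r\subset\Omega$,
\begin{equation}\label{main}
\sup_{B_{r/2}}|\he u|\le c\left(\frac1{|B_r|}\int_{B_r}(\delta+|\he u|^2)^{\frac p2}\,dx\right)^{\frac1p},
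\end{equation}
where $c$ depends only on $n,p,l$ and $L$.
\end{theorem}

\begin{theorem}\label{thm:geo}
Let $\G$ be a compact connected Lie group of dimension $n$. There are integers $s\geq2$ and $C$, depending only on $n$, such that for all integers $\Lambda\ge C$:
\begin{enumerate}
\item At most $C\log\Lambda$ of the scales $t=2^k$, $k\in\mathbb Z$, fail to be $\Lambda$-good.
\item For every $t>0$, all $s$-fold commutators of $S(t,\Lambda)^\Lambda$ lie in $B_{Ct}$.
\item $|B_{2r}|\le C|B_r|$ for every $r>0$.
\end{enumerate}
\end{theorem}

Compactness will be used only through the following property, which holds with $R_0=\infty$:
\begin{equation}\label{H}
\text{for some norm on }\Lie,\qquad\|\Ad g\|\le2\quad\text{for all }g\in B_{R_0}.
\end{equation}
In Sections 3 and 4 we let $\G$ be any connected Lie group satisfying \eqref{H}, define $\nu$ with this norm, and prove both theorems for $r\le R_0$ and $t\le R_0/4$.

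\section{The proof of Theorem \ref{thm:main}}

In this section we assume Theorem \ref{thm:geo}. The constants $c,C>0$ depend only on $n,p,l,L$, and all radii are at most $R_0$. By doubling, there is $q=q(n)$ with $|B_R|\le C(R/r)^q|B_r|$ for $r\le R$.

Right translation by $g\in B_{R_0}$ changes the Haar measure by a factor $|\det\Ad g|^{\pm1}\le2^n$. Integration along a geodesic from $e$ to $g$ therefore gives
$$\int_{B_r}\int_{B_r}|f(x)-f(y)|\,dx\,dy\le\int_{B_{2r}}\int_{B_r}|f(xg)-f(x)|\,dx\,dg\le2^{n+1}r|B_{2r}|\int_{B_{3r}}|\he f|\,dx ,$$
and hence the Poincar\'e inequality
\begin{equation}\label{poincare}
\int_{B(x,r)}|f-f_{B(x,r)}|\,dy\le Cr\int_{B(x,3r)}|\he f|\,dy .
\end{equation}
By \eqref{mono} and \eqref{growth}, $\langle a(\xi),\xi\rangle\ge c|\xi|^p-C\delta^{p/2}$. The De Giorgi--Moser theory thus applies, with constants depending only on $p,l,L$ and the constants in the doubling and Poincar\'e inequalities \cite{CDG93,HK00,KS01}. It shows that solutions are continuous and that, for some $\alpha\in(0,1)$,
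\begin{align}
\frac1{|B_r|}\int_{B(x,r)}|\he u|^p\,dy&\le C\Big(\sqrt\delta+r^{-1}\osc_{B(x,2r)}u\Big)^p,\label{cacc}\\
\osc_{B(x,r')}u&\le C(r'/r)^\alpha\Big(r\sqrt\delta+\osc_{B(x,r)}u\Big),\qquad r'\le r,\label{holder}\\
\osc_{B(x,r)}u&\le Cr\Big(\frac1{|B_{6r}|}\int_{B(x,6r)}(\delta+|\he u|^2)^{\frac p2}\,dy\Big)^{\frac1p},\label{osc}
\end{align}
whenever the largest ball that appears lies in $\Omega$. If $\delta=0$, positive solutions also satisfy Harnack's inequality.

The class of equations, with the same $l$ and $L$, is preserved if we multiply all the $X_i$ by a constant, replace $u$ by $-u$, or replace $u$ and $\delta$ by $u/M$ and $\delta/M^2$. We say that $u$ is \emph{normalized} in a ball $B$ if it is a solution near $B$, $\delta\le1$, and $|u(x)-u(y)|\le1$ for all $x,y\in B$ with $d(x,y)\le1$. In this case, if $B(x,2)\subset B$ and $d(x,y)\le1$, then \eqref{cacc} and \eqref{holder} give
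\begin{equation}\label{norm}
|u(x)-u(y)|\le Cd(x,y)^\alpha,\qquad\int_{B(x,1)}(1+|\he u|)^p\,dz\le C|B_1| .
\end{equation}

The first lemma says that a value taken by the difference of two solutions is almost attained, or exceeded, on a whole large ball.

\begin{lemma}\label{lem:spread}
There is an integer $A\geq2$, depending only on $n,p,l,L$, with the following property. Let $\rho\ge2$, and let $u,v$ be solutions of the same equation, both normalized in $B(x_0,2\rho^A)$. Then there is $y\in B(x_0,\rho^A)$ such that
$$v-u\ge v(x_0)-u(x_0)-\rho^{-1}\quad\text{in }B(y,\rho).$$
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $A$, and since $\rho\ge2$ we absorb them into powers of $\rho$. Let $R=\rho^A$, $w=v-u$ and $H=1+|\he u|+|\he v|$. We may assume $w(x_0)=0$ and $|B_1|=1$. Suppose that every ball $B(y,\rho)$ with $y\in B(x_0,R)$ contains a point where $w<-\rho^{-1}$.

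Fix an integer $J>2q+2$. For $1\le j\le J$ let
$$h=\frac1{2J\rho},\qquad k_j=-\frac1\rho+(2j-1)h,\qquad R_j=\Big(1-\frac j{2J}\Big)R .$$
Let $Z\ni x_0$ be a maximal subset of $B(x_0,R)$ with mutual distances greater than $1$, and let
$$Z_j=\Big\{z\in Z\cap B(x_0,R_j):\ \sup_{B(z,1)}w>k_j\Big\}.$$
Then $\#Z_1\le CR^q$. Also $x_0\in Z_J$, because $k_J=-h$.

Fix $j<J$ and put $\psi=\min\{(w-k_j)^+,h\}$. If $A$ is large, there is a Lipschitz cut-off function $\eta$, equal to $1$ in $B(x_0,R_{j+1}+6\rho)$ and supported in $B(x_0,R_j-1)$, with $|\he\eta|\le C/R$. The part of its support where $\psi\neq0$ is covered by the balls $B(z,1)$, $z\in Z_j$. We test both equations with $\eta\psi$ and subtract. By \eqref{mono}, \eqref{growth} and \eqref{norm},
\begin{equation}\label{upper}
\int\eta\,H^{p-\kappa}|\he\psi|^\kappa\,dx\le\frac CR\sum_{z\in Z_j}\int_{B(z,1)}H^{p-1}\,dx\le\frac CR\,\#Z_j .
\end{equation}

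Now let $z\in Z_{j+1}$. The ball $B(z,\rho)$ contains a point where $w>k_j+2h$ and a point where $w<k_j-h$. By \eqref{norm}, $B(z,2\rho)$ contains two balls of radius $ch^{1/\alpha}$, with $\psi=h$ on one and $\psi=0$ on the other. Their measure is at least $\rho^{-C}$, so \eqref{poincare} and H\"older's inequality give
$$\rho^{-C}\le\int_{B(z,6\rho)}|\he\psi|\,dx\le\Big(\int_{B(z,6\rho)}H^{p-\kappa}|\he\psi|^\kappa dx\Big)^{\frac1\kappa}\Big(\int_{B(z,6\rho)}H^{\frac{\kappa-p}{\kappa-1}}dx\Big)^{1-\frac1\kappa}.$$
Since $0\le\frac{\kappa-p}{\kappa-1}\le1$, the last integral is at most $\rho^C$. Hence
$$\int_{B(z,6\rho)}H^{p-\kappa}|\he\psi|^\kappa\,dx\ge\rho^{-C}.$$
Each point lies in at most $\rho^C$ of these balls, and $\eta=1$ on them. Together with \eqref{upper} this yields
$$\#Z_{j+1}\le\rho^CR^{-1}\#Z_j\le R^{-1/2}\#Z_j$$
for $A$ large. Therefore $1\le\#Z_J\le CR^{q-(J-1)/2}\le CR^{-1/2}$, which is false for $A$ large.
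\end{proof}

In the next two lemmas we assume that
\begin{equation}\label{setting}
\Lambda=4^j\ge C,\qquad t=2^{-j}\text{ is $\Lambda$-good},\qquad u\text{ is normalized in }B_\Lambda .
\end{equation}
For a positive integer $\rho$ let $\Gamma(\rho)=S(t,\Lambda)^{\rho/t}$. By \eqref{dense},
$$\Gamma(\rho)\subset B_{3\rho},\qquad B_\rho\subset\Gamma(\rho)B_t,\qquad\Gamma(\rho)\Gamma(\rho')=\Gamma(\rho+\rho').$$
Let $\mathcal C_k(\rho)\subset\Gamma(4^k\rho)$ be the set of $k$-fold commutators of $\Gamma(\rho)$. For $1\le k\le s$ and $3\rho\le\Lambda^{1/2}$ put
$$\omega_k(\rho)=\sup\{|u(gx)-u(x)|:\ g\in\mathcal C_k(\rho),\ x\in B_\rho\}.$$
All the points used below lie in $B_{C\sqrt\Lambda}\subset B_{\Lambda/2}$. We show that $u$ is almost invariant under commutators.

\begin{lemma}\label{lem:vertical}
Assume \eqref{setting} and let $A_1=11A+1$. If $\rho\ge C$ and $3\rho^{A_1^{s-1}}\le\Lambda^{1/2}$, then $\omega_1(\rho)\le s\rho^{-1}+Ct^\alpha$.
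\end{lemma}

\begin{proof}
It is enough to prove the two estimates
\begin{align}
\omega_s(\rho)&\le Ct^\alpha&&\text{if }3\rho\le\Lambda^{1/2},\label{base}\\
\omega_k(\rho)&\le\rho^{-1}+\omega_{k+1}(\rho^{A_1})&&\text{if }1\le k<s,\ \rho\ge C,\ 3\rho^{A_1}\le\Lambda^{1/2}.\label{step}
\end{align}
For \eqref{base}, let $g\in\mathcal C_s(\rho)$ and write $x\in B_\rho$ as $\gamma b$ with $\gamma\in\Gamma(\rho)$ and $|b|\le t$. Then $\gamma^{-1}g\gamma$ is an $s$-fold commutator of $\Gamma(3\rho)\subset S^\Lambda$. By Theorem \ref{thm:geo}(2), $d(x,gx)=|b^{-1}\gamma^{-1}g\gamma b|\le Ct$, and we apply \eqref{norm}.

For \eqref{step}, let $g=[\gamma,g']$ with $\gamma\in\Gamma(\rho)$ and $g'\in\mathcal C_{k-1}(\rho)$. Let $x_0\in B_\rho$ and $\omega=u(gx_0)-u(x_0)$. As we may replace $u$ by $-u$, we only need an upper bound for $\omega$. Apply Lemma \ref{lem:spread} to $u$ and $u(g\,\cdot)$, with $\rho^{11}$ in place of $\rho$, and move the center of the resulting ball by at most $t$. We obtain $y_0\in\Gamma(2\rho^{11A})$ such that
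\begin{equation}\label{thick}
u(gx)-u(x)\ge\omega-\rho^{-11}\qquad\text{for }x\in B(y_0,\rho^{11}-1).
\end{equation}
Let $N=\rho^3$. By \eqref{expand},
$$[\gamma^N,(g')^N]=\prod_{i=1}^{N^2}f_igf_i^{-1},\qquad f_i\in\Gamma(C\rho^4).$$
Define $y_i=y_{i-1}f_igf_i^{-1}$ and $z_i=y_{i-1}f_i$. For $\rho\ge C$ we have $d(y_0,y_i)\le C\rho^{10}\le\rho^{11}-1$, $z_i\in\Gamma(\rho^{A_1})$ and $gy_{i-1}\in B_{\rho^{A_1}}$. Moreover,
$$y_i=z_igz_i^{-1}y_{i-1}=[z_i,g]\,gy_{i-1},\qquad[z_i,g]\in\mathcal C_{k+1}(\rho^{A_1}).$$
Thus \eqref{thick} gives
$$u(y_i)-u(y_{i-1})\ge\omega-\rho^{-11}-\omega_{k+1}(\rho^{A_1}).$$
On the other hand $d(y_0,y_{N^2})=|[\gamma^N,(g')^N]|\le CN\rho$, so these $N^2$ increments add up to at most $CN\rho$. Hence $\omega\le C\rho^{-2}+\rho^{-11}+\omega_{k+1}(\rho^{A_1})$, and \eqref{step} follows.
\end{proof}

\begin{lemma}\label{lem:half}
There is $\beta>0$, depending only on $n,p,l,L$, such that under \eqref{setting}, for all $g\in B_1$,
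$$|u(g)-u(e)|\le\tfrac12D+C\Lambda^{-\beta},$$
where $D=\sup\{|u(x)-u(y)|:x,y\in B_\Lambda,\ d(x,y)\le2\}$.
\end{lemma}

\begin{proof}
Again we only need to bound $\omega=u(g)-u(e)$ from above. Write $g=\gamma b$ with $\gamma\in\Gamma(1)$ and $|b|\le t$. Then $|\gamma|\le1+t$, and $w(x)=u(\gamma x)-u(x)$ satisfies $w(e)\ge\omega-Ct^\alpha$.

Let $\rho$ be the integer part of $\Lambda^{1/(4A_1^s)}$. Lemma \ref{lem:spread} provides $y\in\Gamma(\rho^A)$ with $w\ge\omega-Ct^\alpha-\rho^{-1}$ in $B(y,\rho-1)$, in particular at $y$ and at $y\gamma$. We have
$$y\gamma=[y,\gamma]\,\gamma y,\qquad y\gamma^2=[y,\gamma]\,\gamma(y\gamma).$$
By Lemma \ref{lem:vertical}, applied with $\rho^{A_1}$ in place of $\rho$,
$$u(y\gamma^2)-u(y)\ge w(y)+w(y\gamma)-2\omega_1(\rho^{A_1})\ge2\omega-C(\rho^{-1}+t^\alpha).$$
Since $|\gamma^2|\le2+2t$, the left side is at most $D+Ct^\alpha$. Both $\rho^{-1}$ and $t=\Lambda^{-1/2}$ are bounded by constant multiples of negative powers of $\Lambda$.
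\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $u$ be a solution near $B_1$, with $R_0\ge1$. For $k\ge5$ put $r_k=2^{-k}$, $\rho_k=\frac14+4\cdot2^{-k/2}$, and
$$M_k=\sqrt\delta+r_k^{-1}\sup\{|u(x)-u(y)|:\ x,y\in B_{\rho_k},\ d(x,y)\le r_k\}.$$
We have $M_5\le\sqrt\delta+32\osc_{B_1}u$ and $M_k\le2M_{k-1}$.

Let $j_0\geq1$ be such that $4^{j_0}$ exceeds the constants in \eqref{setting} and Theorem \ref{thm:geo}. For $k\geq6$, let $j(k)$ be the largest $j\in[j_0,k/4]$ for which $2^{-j}r_k$ is $4^j$-good, and let $j(k)=0$ if there is none. We claim that
\begin{equation}\label{rec}
M_k\le\big(1+C\,4^{-\beta j(k)}\big)M_{k-1}.
\end{equation}
This is clear if $j(k)=0$ or $M_{k-1}=0$. Otherwise let $\Lambda=4^{j(k)}$ and $x\in B_{\rho_k}$. As $\Lambda r_k\le2^{-k/2}\le\rho_{k-1}-\rho_k$, we have $B(x,\Lambda r_k)\subset B_{\rho_{k-1}}$. So the function
$$z\mapsto\frac{u(xz)}{2M_{k-1}r_k}$$
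satisfies \eqref{setting} for the vector fields $r_kX_i$, with $D\le1-\sqrt\delta/M_{k-1}$. Lemma \ref{lem:half} gives \eqref{rec}.

If $j\ge j_0$ and $j(k)<j$, then either $k<4j$ or $2^{-j-k}$ is not $4^j$-good. By Theorem \ref{thm:geo}(1) this happens for at most $Cj$ values of $k$. Consequently
$$\sum_k4^{-\beta j(k)}\le C\sum_{j\ge0}(j+1)4^{-\beta j}\le C,$$
and $M_k\le CM_5$ for all $k$. Thus $u$ is locally Lipschitz with respect to $d$ in the interior of $B_{1/4}$, with constant $CM_5$. Rescaling and translating, we find that
\begin{equation}\label{oscform}
|\he u|\le C\Big(\sqrt\delta+r^{-1}\osc_{B(x,r)}u\Big)\quad\text{a.e. in }B(x,r/5)
\end{equation}
whenever $B(x,r)\subset\Omega$ and $r\le R_0$. To obtain \eqref{main}, apply \eqref{oscform} and \eqref{osc} to the balls $B(x,r/12)$, $x\in B_{r/2}$, and use doubling.
\end{proof}

\section{The proof of Theorem \ref{thm:geo}}

In this section $c$, $C$ and the constants implied by $O(\cdot)$ depend only on $n$. We take $\Lambda\ge C$ and write $\theta=\Lambda^{-4}$.

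\begin{proof}[Proof of Theorem \ref{thm:geo}(1)]
For $t\le R_0$ let $P(t)$ be the largest cardinality of a set $F\subset B_t$ with $\nu(f^{-1}f')>\theta/4$ for all distinct $f,f'\in F$. By \eqref{H}, the operators $\Ad f$, $f\in F$, are $\theta/8$-separated in a ball of radius $2$ of a normed space of dimension $n^2$. So $P(t)\le(1+32/\theta)^{n^2}$.

Suppose that $t\le R_0/4$ is not $\Lambda$-good, and choose $g\in B_{2t}\setminus SB_t$. Let $F$ realize $P(t/2)$ and let $f,f'\in F$. If $\nu(f^{-1}gf')\le\theta/4$, then
$$\sigma=gf'f^{-1}=f(f^{-1}gf')f^{-1}$$
belongs to $S$ and $g=\sigma f(f')^{-1}\in SB_t$, which is false. So the set $F\cup gF$ shows that $P(4t)\ge2P(t/2)$. Since $P$ is nondecreasing, this occurs for at most $3n^2\log_2(1+32/\theta)$ dyadic values of $t$.
\end{proof}

For the other two parts we linearize the commutators. The following lemma takes the place of a bound on the step. We write $\N^j$ for the set of products of $j$ elements of $\N$, and $\N^0=\{I\}$.

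\begin{lemma}\label{lem:words}
There is $k_0=k_0(n)\geq1$ with the following property. Let $\N$ be a set of operators of norm at most $\vartheta$ on an $n$-dimensional normed space. Then each element of $\N^{k_0}$ is a finite sum $\sum\lambda_iW_i$ with
$$W_i\in\N^{j_i},\qquad0\le j_i<k_0,\qquad\sum|\lambda_i|\vartheta^{j_i-k_0}\le C .$$
\end{lemma}

\begin{proof}
By scaling we may take $\vartheta=1$. Let $\mathcal R$ be the ring of real polynomials in the entries of $n^2$ generic $n\times n$ matrices $Y_1,\dots,Y_{n^2}$. By Hilbert's basis theorem, the $\mathcal R$-submodule of $M_n(\mathcal R)$ generated by all words in the $Y_i$ is generated by the words of length less than some $k_0$. Express each of the finitely many words of length $k_0$ as a combination of shorter words with coefficients in $\mathcal R$.

In an Auerbach basis, the entries of the elements of $\N$ are bounded by $1$. Choose in $\N$ a basis of its linear span whose determinant is at least half of the supremum. By Cramer's rule, every element of $\N$ has coordinates bounded by $2$ in this basis. It remains to expand the given product and to substitute the basis elements, completed by zeros, for the $Y_i$.
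\end{proof}

After rescaling we assume $t=1$, so that $R_0\ge4$. Let
$$S'=S\cup\{[g,\sigma]^{\pm1}:g\in B_3,\ \sigma\in S\},\qquad\N=\{\Ad\gamma-I:\gamma\in S'\}.$$
The set $S'$ is symmetric and contained in $B_{12}$. By \eqref{H}, $\nu\le9\theta$ on $S'$.

Let $\sigma\in S$ and let $g\colon[0,3]\to\G$ be a subunitary curve with $g(0)=e$. Then $[g(\tau),\sigma]$ is a Lipschitz path in $S'$ which starts at $e$. It has a continuous logarithm $\eta(\tau)\in\Lie$:
\begin{equation}\label{log}
\eta(0)=0,\qquad\exp\eta(\tau)=[g(\tau),\sigma],\qquad\ad\eta(\tau)=\log\Ad[g(\tau),\sigma],
\end{equation}
where $\log$ is given by its power series at $I$. Indeed, on the open set $\{\eta:\|\ad\eta\|<1/2\}$ the left-trivialized differential of $\exp$ has an inverse of norm at most $2$. So the path lifts as long as the lift stays in this set, and the last identity in \eqref{log} keeps $\|\ad\eta(\tau)\|\le18\theta<1/4$.

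Let $E\subset\Lie$ be the set of all the values $\eta(\tau)$, for all choices of $\sigma$ and of the curve. It is bounded, since the paths have a common Lipschitz constant in any fixed left-invariant Riemannian metric. For $\Lambda^{-3}\le\eps\le1/4$ define
$$E_\eps=\bigcup_{0\le k<k_0}\eps^{-k}\N^kE,\qquad K_\eps=\text{the closed convex hull of }E_\eps\cup(-E_\eps).$$
The span $\K$ of $K_\eps$ does not depend on $\eps$. Let $\|\cdot\|_\eps$ be the norm on $\K$ with unit ball $K_\eps$. We use the same symbol for the corresponding operator norm.

\begin{lemma}\label{lem:norm}
The space $\K$ is a Lie subalgebra, invariant under $\Ad\gamma$ for $\gamma\in S'$. For such $\gamma$ and all $\xi,\eta\in\K$,
$$\|\Ad\gamma-I\|_\eps\le\eps,\qquad\|[\xi,\eta]\|_\eps\le C\eps\|\xi\|_\eps\|\eta\|_\eps .$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:words} with $\vartheta=9\theta$. Since $\vartheta/\eps\le9/\Lambda$, we get
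$$\eps^{-k_0}\N^{k_0}E\subset C(\vartheta/\eps)K_\eps\subset K_\eps .$$
Hence $\N K_\eps\subset\eps K_\eps$, which is the first estimate.

If $\eta\in E$, then by \eqref{log} the operator $\ad\eta$ preserves $\K$ and $\|\ad\eta\|_\eps\le2\eps$. For $\gamma\in S'$ we have
$$\ad\big((\Ad\gamma-I)\eta\big)=\Ad\gamma\,(\ad\eta)\Ad\gamma^{-1}-\ad\eta .$$
So if $\ad\eta$ preserves $\K$, this operator does too, and its norm is at most $3\eps\|\ad\eta\|_\eps$. It follows that $\|\ad\eta\|_\eps\le2\cdot3^{k_0}\eps$ for $\eta\in E_\eps$, and therefore for $\eta\in K_\eps$.
\end{proof}

By Lemma \ref{lem:norm}, the Campbell--Hausdorff series $\xi*\eta$ converges in $\K$ when $\|\xi\|_\eps,\|\eta\|_\eps\le c/\eps$. It is continuous there, and $\exp(\xi*\eta)=\exp\xi\exp\eta$ by analytic continuation. Each nonlinear term of the series is an iterated bracket ending in $[\xi,\eta]=[\xi,\xi+\eta]$. Thus
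\begin{equation}\label{bch1}
\|\xi*\eta-(\xi+\eta)\|_\eps\le C\eps\|\xi\|_\eps\min\{\|\eta\|_\eps,\|\xi+\eta\|_\eps\}.
\end{equation}
By induction, if $\sum\|\xi_i\|_\eps\le T\le c/\eps$, then
\begin{equation}\label{bch2}
\Big\|\xi_1*\cdots*\xi_N-\sum\xi_i\Big\|_\eps\le C\eps T^2\le T .
\end{equation}
Next, let $\gamma\in\G$ be such that $W=\Ad\gamma-I$ preserves $\K$ and $\|W\|_\eps\le1$. For $\|\eta\|_\eps\le c/\eps$ put $\Phi_\gamma\eta=(\Ad\gamma\,\eta)*(-\eta)$. Then \eqref{bch1} gives
\begin{equation}\label{bch3}
[\gamma,\exp\eta]=\exp\Phi_\gamma\eta,\qquad\|\Phi_\gamma\eta-W\eta\|_\eps\le C\eps\|\eta\|_\eps\|W\eta\|_\eps\le\|W\eta\|_\eps .
\end{equation}

\begin{lemma}\label{lem:ball}
There are $\eps_0\in(0,1/4]$ and $C_0$, depending only on $n$, such that $\exp K_{\eps_0}\subset B_{C_0}$.
\end{lemma}

\begin{proof}
We will choose a large number $T$ and then a small $\eps$ with $\eps T^2\le c$, both depending only on $n$. For $\Lambda\geq C$ this $\eps$ is admissible. The implied constants below do not depend on $T$ or $\eps$.

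Let $n'=\dim\K$, which we may assume positive. Choose a basis $e_1,\dots,e_{n'}$ of $\K$ in $E_\eps$ whose determinant is at least half of the supremum. The coordinates of any $\xi\in\K$ in this basis are bounded by $2\|\xi\|_\eps$.

Fix $i$ and write
$$e_i=\eps^{-k}(\Ad\gamma_k-I)\cdots(\Ad\gamma_1-I)\,\eta(\tau_0),$$
with $k<k_0$, $\gamma_1,\dots,\gamma_k\in S'$ and $\eta$ as in \eqref{log}. The path
$$\zeta(\tau)=\Phi_{\gamma_k}\cdots\Phi_{\gamma_1}\eta(\tau\tau_0),\qquad0\le\tau\le1,$$
is continuous and $\zeta(0)=0$. By \eqref{bch3} and induction on $k$,
$$\|\zeta(\tau)\|_\eps\le(2\eps)^k,\qquad\|\zeta(1)-\eps^ke_i\|_\eps\le C\eps^{k+1},\qquad\exp\zeta(\tau)\in B_C .$$
The last inclusion holds because $\exp\zeta(\tau)$ is a $k$-fold commutator of $S'$.

We now repeat this path periodically. For $|\lambda|\le T$ write $\eps^{-k}\lambda=N+\tau$ with $N\in\mathbb Z$ and $0\le\tau<1$, and set
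$$\xi_i(\lambda)=\big(N\zeta(1)\big)*\zeta(\tau).$$
This is a continuous function of $\lambda$. It satisfies $\exp\xi_i(\lambda)\in B_{CT\eps^{-k_0}}$, and $\|\xi_i(\lambda)-\lambda e_i\|_\eps\le C$ by \eqref{bch1}. By \eqref{bch2}, the continuous map
$$F(\lambda_1,\dots,\lambda_{n'})=\xi_1(\lambda_1)*\cdots*\xi_{n'}(\lambda_{n'})$$
equals $\sum\lambda_ie_i+O(1)$ on $[-T,T]^{n'}$. So in coordinates $|F(\lambda)-\lambda|_\infty\le C_1$, with $C_1=C_1(n)$.

Take $T=C_1+2$ and then fix $\eps=\eps_0$. For $y\in[-2,2]^{n'}$ the map $\lambda\mapsto y+\lambda-F(\lambda)$ sends $[-T,T]^{n'}$ into itself, and it has a fixed point by Brouwer's theorem. Thus $K_{\eps_0}$ is contained in the image of $F$, while $\exp F(\lambda)\in B_{nCT\eps_0^{-k_0}}$ for all $\lambda$.
\end{proof}

From now on $\eps=\Lambda^{-3}$. Since $K_\eps\subset\Lambda^{3k_0}K_{\eps_0}$, Lemma \ref{lem:ball} shows that
\begin{equation}\label{small}
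\xi\in\K,\quad\|\xi\|_\eps\le\Lambda^{-3k_0}\quad\Longrightarrow\quad\exp\xi\in B_{C_0}.
\end{equation}
By Lemma \ref{lem:norm} we also have
\begin{equation}\label{Adsmall}
\|\Ad f-I\|_\eps\le(1+\eps)^{2\Lambda}-1\le C\Lambda^{-2}\qquad\text{for }f\in S^{2\Lambda}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:geo}(2)]
Let $\gamma,\gamma'\in S^\Lambda$. By \eqref{expand}, $[\gamma,\gamma']$ is a product of $\Lambda^2$ elements $\exp(\Ad f\,\eta)$ with $f\in S^{2\Lambda}$ and $\eta\in E$. By \eqref{Adsmall} and \eqref{bch2}, it equals $\exp\zeta$ with $\|\zeta\|_\eps\le4\Lambda^2$. By \eqref{bch3} and \eqref{Adsmall}, each further commutator with an element of $S^\Lambda$ multiplies the norm by at most $C\Lambda^{-2}\le\Lambda^{-1}$. So a $k$-fold commutator of $S^\Lambda$ has the form $\exp\zeta$ with $\|\zeta\|_\eps\le4\Lambda^{3-k}$. We take $s=3k_0+4$ and apply \eqref{small}.
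\end{proof}

\begin{lemma}\label{lem:cover}
Suppose that the scale $1$ is $\Lambda$-good, and let $x\in B_\Lambda$. Then $B_1x$ is covered by at most $C(n,\Lambda)$ balls of radius $C_2=C_0+2$.
\end{lemma}

\begin{proof}
Write $x=\gamma b'$ with $\gamma\in S^\Lambda$ and $b'\in B_1$. For $b\in B_1$ we have
$$bx=\gamma\,[b,\gamma^{-1}]^{-1}\,bb'.$$
By \eqref{expand}, $[b,\gamma^{-1}]$ is a product of $\Lambda$ elements $\exp(\Ad f\,\eta)$ with $f\in S^\Lambda$ and $\eta\in E$. So its inverse is $\exp\zeta$ with $\|\zeta\|_\eps\le4\Lambda$. The ball of radius $4\Lambda$ in $\K$ has a $\frac12\Lambda^{-3k_0}$-net with at most $C(n,\Lambda)$ points. If $\zeta'$ is the point of the net closest to $\zeta$, then $\|(-\zeta')*\zeta\|_\eps\le\Lambda^{-3k_0}$ by \eqref{bch1}. Hence $bx\in\gamma\exp(\zeta')B_{C_0+2}$ by \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}(3)]
Fix $\Lambda$, depending only on $n$, so large that $\ell=\Lambda/(4n)\ge8nC_2$. Suppose first that the scale $1$ is $\Lambda$-good. Let $Y$ be a maximal subset of $B_\ell$ with mutual distances greater than $4nC_2$. We claim that $\#Y\le C$.

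For $y\in Y$ fix a geodesic $g_y\colon[0,1]\to B_\ell$ from $e$ to $y$. Given $y_1,\dots,y_{n+1}\in Y$, consider the map
$$\Psi\colon[0,1]^{n+1}\to\G,\qquad\Psi(\tau)=g_{y_1}(\tau_1)\cdots g_{y_{n+1}}(\tau_{n+1}).$$
The images of some pair of opposite faces intersect; this is a form of Lebesgue's covering lemma. Indeed, otherwise there would be smooth functions $\phi_i$ on $\G$, equal to $0$ on $\Psi(\{\tau_i=0\})$ and to $1$ on $\Psi(\{\tau_i=1\})$. By the Poincar\'e--Miranda theorem, the image of $(\phi_1,\dots,\phi_{n+1})$ would contain the unit cube, which is impossible since $\dim\G=n$.

So for some $i$ there is an identity $UV=U'y_iV'$, where $U,U'$ are products of points of the geodesics $g_{y_j}$ with $j<i$, and $V,V'$ are products of points of those with $j>i$. Therefore $y_i=(U')^{-1}UV(V')^{-1}$ lies in a set $Q_i$, determined by $i$ and the points $y_j$ with $j\ne i$, which is a product of $2n$ geodesics or inverses of geodesics.

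Each of these $2n$ factors is covered by at most $\ell+1$ sets $xB_1$ or $B_1x$ with $|x|\le\ell$. So $Q_i$ is covered by at most $C$ sets
$$x_0B_1x_1B_1\cdots B_1x_{2n},\qquad\sum|x_j|\le\Lambda/2 .$$
We cover such a set from right to left. Suppose that a tail of the product is covered by balls $xB_{jC_2}$, $j<2n$, which meet it. Then $|x|\le\Lambda/2+2n+2nC_2\le\Lambda$, and by Lemma \ref{lem:cover} each set $B_1xB_{jC_2}$ is covered by at most $C$ balls of radius $(j+1)C_2$. Left translations map balls to balls. It follows that $Q_i$ is covered by at most $C$ balls of radius $2nC_2$, and so it contains at most $C$ points of $Y$.

Counting the $(n+1)$-tuples in $Y$, we obtain
$$(\#Y)^{n+1}\le(n+1)\,C\,(\#Y)^n ,$$
which proves the claim. By maximality, $B_\ell\subset YB_{\ell/2}$.

Now let $r\le R_0$. By part (1) there is a $\Lambda$-good scale $t\in[cr,r/\Lambda]$. By rescaling, $B_{\ell t}\subset YB_{\ell t/2}$ for a set $Y$ with $\#Y\le C$. By induction, $B_{(k+1)\ell t/2}\subset Y^kB_{\ell t/2}$ for all $k$. A value $k\le C$ gives $|B_{2r}|\le C|B_{\ell t/2}|\le C|B_r|$.
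\end{proof}

\section{The case of a general connected Lie group}

Let $\G$ be any connected Lie group of dimension $n$, with left-invariant vector fields $X_1,\dots,X_m$ satisfying H\"ormander's condition. Its volume entropy is
$$\Ent=\limsup_{R\to\infty}\frac1R\log|B_R| .$$
It vanishes if $\G$ has polynomial growth. We define it in the same way for a homogeneous Riemannian manifold.

\begin{theorem}\label{thm:general}
Let $1<p<\infty$ and let $u$ be a weak solution of \eqref{eq}. Then \eqref{main} holds, with $c$ depending only on $n,p,l$ and $L$, for every ball $B_r\subset\Omega$ with $4r\Ent\le1$. In particular, if $\G$ has polynomial growth, it holds for all radii.
\end{theorem}

\begin{cor}\label{cor:CY}
Let $u$ be a positive $p$-harmonic function in a domain containing a ball $B_r$, either of $\G$ or of a connected homogeneous Riemannian manifold of dimension $n$. Then
$$|\he\log u|\le c(n,p)\Big(\frac1r+\Ent\Big)\quad\text{a.e. in }B_{r/2},$$
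where in the Riemannian case $\he$ is the usual gradient.
\end{cor}

A lower Ricci bound $-(n-1)k$ implies $\Ent\le(n-1)\sqrt k$. So on homogeneous manifolds Corollary \ref{cor:CY} contains the estimate of \cite{WZ11}. The term $\Ent$ is necessary: in the upper half-space model of hyperbolic space, $u=x_n^{(n-1)/(p-1)}$ is $p$-harmonic and $|\nabla\log u|=\Ent/(p-1)$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
We need only verify \eqref{H} with $R_0=r$. Start from any norm $|\cdot|_0$ on $\Lie$, and let
$$\chi=\limsup_{k\to\infty}\frac1k\log\max_{g\in B_k}\|\Ad g\|_0 .$$
Suppose we know that $\chi\le2\Ent$. Then $\chi'=r^{-1}\log2>\chi$. As in \cite{RS60},
$$\|\xi\|=\sup_{g\in\G}e^{-\chi'|g|}\,|\Ad g\,\xi|_0$$
is a norm for which $\|\Ad g\|\le e^{\chi'|g|}$. This gives \eqref{H}.

It remains to prove $\chi\le2\Ent$. The theorem of Berger and Wang \cite{BW92} states that, for a bounded set of matrices, the exponential growth rate of the largest norm of a product of length $k$ equals that of the largest spectral radius of such a product. We apply it to $\Ad(B_1)$. It then suffices to show that $\log\lambda\le2|g|\Ent$ whenever $\Ad g$ has an eigenvalue of modulus greater than $\lambda>1$.

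Let $\xi\ne0$ be a real vector in the sum of the generalized eigenspaces of $\Ad g$ for the eigenvalues of modulus greater than $\lambda$. Since $\Ad g$ fixes the center of $\Lie$, we have $\ad\xi\ne0$. Let $\Pi$ be the spectral projection of the operator $W\mapsto\Ad g\,W\Ad g^{-1}$ on $\operatorname{End}(\Lie)$ for the eigenvalues of modulus greater than $\lambda$. Then $\Pi I=0$ and $\Pi\ad\xi=\ad\xi$. So there are $c_1,\tau_0>0$ such that the elements $x_N(\tau)=g^N\exp(\tau\xi)g^{-N}$ satisfy
$$\|\Pi\Ad x_N(\tau)\|_0\ge c_1\lambda^N|\tau|\qquad\text{for }|\tau|\le\tau_0,\ N\ge1 .$$
The function $\|\Pi\Ad x\|_0$ is bounded on $B_2$, and $x_N(\tau)^{-1}x_N(\tau')=x_N(\tau'-\tau)$. Hence the curve $x_N([0,\tau_0])$ contains at least $c_2\lambda^N$ points at mutual distances greater than $2$. It lies in $B_{2N|g|+c_3}$, where $c_2,c_3>0$ do not depend on $N$. Thus $|B_{2N|g|+c_3+1}|\ge c_2\lambda^N|B_1|$, and we let $N\to\infty$.
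\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CY}]
On $\G$, apply \eqref{oscform} and Harnack's inequality on balls whose radius is a small multiple of $(r^{-1}+\Ent)^{-1}$.

A homogeneous Riemannian manifold has the form $\G/\mathbb K$, where $\G$ is the identity component of its isometry group, $\mathbb K$ is compact, and $\dim\G\le n(n+1)/2$. Give $\G$ a left-invariant and right $\mathbb K$-invariant metric for which the projection is a Riemannian submersion. Balls project onto balls and the fibers are compact, so the two entropies agree. Averaging test functions over $\mathbb K$ shows that the lift of $u$ is $p$-harmonic on $\G$, and the length of the gradient is unchanged.
\end{proof}

\begin{remark}\label{rem:sharp}
There is no uniform version of the $C^{1,\alpha}$ estimate in this class. The group of rigid motions of the plane has polynomial growth. In the coordinates $(x,y,\vartheta)$ take
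$$X_1=\omega\,\partial_\vartheta,\qquad X_2=\cos\vartheta\,\partial_x+\sin\vartheta\,\partial_y .$$
The function $u=x$ is $p$-harmonic for every $p$, and $|\he u|=|\cos\vartheta|\le1$. This quantity passes from $1$ to $0$ within distance $\pi/(2\omega)$, and $\omega$ is arbitrary.
\end{remark}

\begin{thebibliography}{CCLO19}

\bibitem[BW92]{BW92} M. A. Berger and Y. Wang, \emph{Bounded semigroups of matrices}, Linear Algebra Appl. 166 (1992).

\bibitem[BZ26]{BZ26} C. Bi and Y. Zhang, \emph{Left-invariant metrics on step-two Carnot groups are uniformly doubling}, arXiv:2608.06974.

\bibitem[BGT12]{BGT12} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[CC16]{CC16} L. Capogna and G. Citti, \emph{Regularity for subelliptic PDE through uniform estimates in multi-scale geometries}, Bull. Math. Sci. 6 (2016).

\bibitem[CCLO19]{CCLO19} L. Capogna, G. Citti, E. Le Donne and A. Ottazzi, \emph{Conformality and $Q$-harmonicity in sub-Riemannian manifolds}, J. Math. Pures Appl. 122 (2019).

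\bibitem[CDG93]{CDG93} L. Capogna, D. Danielli and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations 18 (1993).

\bibitem[CY75]{CY75} S. Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem[CM22]{CM22} G. Citti and S. Mukherjee, \emph{Regularity of quasi-linear equations with H\"ormander vector fields of step two}, Adv. Math. 408 (2022).

\bibitem[DM18]{DM18} A. Domokos and J. J. Manfredi, \emph{$C^{1,\alpha}$-subelliptic regularity on $\SU(3)$ and compact, semi-simple Lie groups}, arXiv preprint, 2018.

\bibitem[EGS18]{EGS18} N. Eldredge, M. Gordina and L. Saloff-Coste, \emph{Left-invariant geometries on $\SU(2)$ are uniformly doubling}, Geom. Funct. Anal. 28 (2018).

\bibitem[EGS24]{EGS24} N. Eldredge, M. Gordina and L. Saloff-Coste, \emph{Uniform doubling for abelian products with $\SU(2)$}, arXiv:2412.17102.

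\bibitem[EGS26]{EGS26} N. Eldredge, M. Gordina and L. Saloff-Coste, \emph{Uniform doubling for nilpotent Lie groups}, arXiv:2611.39365.

\bibitem[G69]{G69} M. Goto, \emph{On an arcwise connected subgroup of a Lie group}, Proc. Amer. Math. Soc. 20 (1969).

\bibitem[HK00]{HK00} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem[KS01]{KS01} J. Kinnunen and N. Shanmugalingam, \emph{Regularity of quasi-minimizers on metric spaces}, Manuscripta Math. 105 (2001).

\bibitem[MZ21]{MZ21} S. Mukherjee and X. Zhong, \emph{$C^{1,\alpha}$-regularity for variational problems in the Heisenberg group}, Anal. PDE 14 (2021).

\bibitem[NSW85]{NSW85} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985).

\bibitem[RS60]{RS60} G.-C. Rota and G. Strang, \emph{A note on the joint spectral radius}, Indag. Math. 22 (1960).

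\bibitem[SC90]{SC90} L. Saloff-Coste, \emph{Analyse sur les groupes de Lie \`a croissance polyn\^omiale}, Ark. Mat. 28 (1990).

\bibitem[S26]{S26} N. P. Souris, \emph{Uniform doubling on compact homogeneous spaces with cyclic Lie brackets}, arXiv:2609.06765.

\bibitem[WZ11]{WZ11} X. Wang and L. Zhang, \emph{Local gradient estimate for $p$-harmonic functions on Riemannian manifolds}, Comm. Anal. Geom. 19 (2011).

\bibitem[Z17]{Z17} X. Zhong, \emph{Regularity for variational problems in the Heisenberg group}, arXiv:1711.03284.

\end{thebibliography}
\end{document}
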